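\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Ritt's second theorem for projective space]
{Ritt's second theorem for projective space and log Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

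\begin{abstract}
We study the equation $f\circ g=h\circ k$ for endomorphisms of $\pp^n$.
In each dimension, we prove an analogue of Ritt's second theorem for all but
finitely many pairs of prime degrees $\deg f<\deg h$. The branch pair of $f$ is
log canonical with nef anti-log canonical class and, if $\deg f$ is large, then
$f$ is a quotient of an isogeny of torus bundles over abelian varieties.
For arbitrary large degrees, we show that every reduced solution lies over a
log Calabi--Yau pair that is birationally a finite quotient of a toric
log Calabi--Yau fibration over an abelian variety.
Examples show that prime degrees cannot be replaced with coprime degrees
in the first statement.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An endomorphism $f$ of $\pp^n$ has {\em degree} $a$ if $f^*\OO(1)\simeq\OO(a)$.
A {\em Ritt square} of type $(a,b)$, with $2\leq a\leq b$, is a commutative diagram
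\[
\xymatrix{
\pp^n\ar[r]^-{g}\ar[d]_-{k} & \pp^n\ar[d]^-{f}\\
\pp^n\ar[r]_-{h} & \pp^n
}
\]
that is reduced in the following sense: $\deg f=\deg k=a$, $\deg g=\deg h=b$, and
$(g,k)$ is birational onto its image. The last condition is automatic if $a$ and $b$
are coprime. For polynomials in one variable of coprime degrees, Ritt's second
theorem~\cite{Rit22} says that, up to linear changes of variables, there are only
the squares
\[
z^a\circ z^rP(z^a)=z^rP(z)^a\circ z^a
\qquad\text{and}\qquad
T_a\circ T_b=T_b\circ T_a,
\]
where $T_a$ is the Chebyshev polynomial. In both cases, $f$ is a quotient of an isogeny
of the multiplicative group. The aim of this article is to prove a theorem of this
kind in every dimension.

For a prime divisor $B\subset\pp^n$, let $\nu_B$ be the least common multiple of the
ramification indices of $f$ over $B$, and set $\Delta_f:=\sum_B(1-1/\nu_B)B$.
We say that $f$ is of {\em Calabi--Yau type} if $(\pp^n,\Delta_f)$ is log canonical and
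$-(K_{\pp^n}+\Delta_f)$ is nef. Equivalently, the Galois closure of $f$ is a log canonical
variety that is either Fano or Calabi--Yau.
A {\em torus bundle} is a principal bundle under an algebraic torus over an abelian
variety. We say that $f$ is a {\em quotient of an isogeny} if, after a generically
Galois base change, it becomes an \'etale cover of a torus bundle
(see Definition~\ref{def:isogeny}). Power maps, Chebyshev maps of root systems, and Latt\`es
maps are of this form. Our first result is the following.

\begin{theorem}\label{thm:prime}
For every $n$, there is a constant $C_0$ with the following property.
Let $a<b$ be primes with $b\geq C_0$. Let $f,g,h,k$ be endomorphisms of $\pp^n$ of
degrees $a,b,b,a$ with $f\circ g=h\circ k$. Then $f$ is of Calabi--Yau type.
If also $a\geq C_0$, then $f$ is a quotient of an isogeny.
\end{theorem}

Theorem~\ref{thm:prime} follows from a statement about arbitrary degrees.
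A {\em standard pair} is a log Calabi--Yau pair $(\pp^n,\Delta)$ with standard
coefficients. We define the log pull-back $f^\sharp\Delta$ by
$K_{\pp^n}+f^\sharp\Delta=f^*(K_{\pp^n}+\Delta)$. It need not be effective.
We say that $f$ is a {\em cover} of $(\pp^n,\Delta)$ if $f^\sharp\Delta$ has standard
coefficients. A {\em Galois toric cover} of the pair exhibits it, birationally, as a
finite quotient of a toric log Calabi--Yau fibration over an abelian variety
(see Definition~\ref{def:toric-cover}).

\begin{theorem}\label{thm:main}
For every $n$, there is a constant $C$ such that the following statements hold for every
Ritt square of type $(a,b)$ on $\pp^n$.
\begin{enumerate}
\item If $b\geq Ca$, then $f$ is of Calabi--Yau type.
\item If $a\geq C$, then there is a standard pair $(\pp^n,\Delta)$ with a Galois toric
cover of degree at most $C$, such that the support of $f^\sharp\Delta$ has degree
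at most $C$.
\item Assume that $a\geq C$, and that either $b\geq Ca$, or $a$ and $b$ are coprime and
have no prime factor less than $C$. Then the pair in {\rm (2)} can be chosen so that $f$ is a
cover of it. In particular, $f$ is of Calabi--Yau type and is a quotient of an isogeny.
\end{enumerate}
\end{theorem}

The ramification divisor of $f$ has degree $(n+1)(a-1)$. Statement (2) says that, outside
a hypersurface of bounded degree, $f$ ramifies exactly as $\Delta$ prescribes.
Examples~\ref{ex:equal} and~\ref{ex:mixed} show that this error cannot be removed
in general, and that both arithmetic conditions in (3) are needed.
The constant $C$ that we obtain is not effective.

We recall what is known. Ritt's theorem was extended in one variable by
Fried~\cite{Fri73}, Zannier~\cite{Zan93}, and Bilu and Tichy~\cite{BT00};
see also~\cite{ZM08}. The closest result is due to Pakovich~\cite{Pak18}, who proved
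Theorem~\ref{thm:main}(1) for $n=1$, with $C=84$, by attaching the orbifold
$(\pp^1,\Delta_f)$ to a rational function. In higher dimensions, the results that we know
of concern iteration. Dinh and Sibony~\cite{DS02} described commuting endomorphisms of
$\pp^n$ of multiplicatively independent degrees, and Zhang~\cite{Zha26} studied
decompositions of the iterates of a general endomorphism.

The starting point of this work is the theorem of Moraga, Y\'a\~nez, and
Yeong~\cite[Theorem 1.4]{MYY24}. They consider a log Calabi--Yau pair on a klt type variety
that is preserved by a polarized endomorphism, and they show that a modification of the pair
is a finite quotient of a toric log Calabi--Yau fibration over an abelian variety.
Their argument needs an invariant pair and uses the whole tower of iterates.
A Ritt square provides neither. We construct the pair from the equation, and we replace
the tower with the following criterion. It involves one endomorphism, which does not have
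to preserve the pair or to be a cover of it.

\begin{theorem}\label{thm:flat}
For every $n$, there are constants $\epsilon>0$ and $M$ with the following property.
Let $(\pp^n,\Delta)$ be a standard pair. Assume that there is an endomorphism $f$ of degree
$a$ for which the support of the positive part of $f^\sharp\Delta$ has degree at most
$\epsilon a$. Then $(\pp^n,\Delta)$ has a Galois toric cover of degree at most $M$.
\end{theorem}

Applied to a high iterate of an endomorphism that preserves the pair,
Theorem~\ref{thm:flat} gives the conclusion of~\cite{MYY24} for $\pp^n$, up to birational
equivalence.

\subsection{Sketch of the proofs}
We begin with Theorem~\ref{thm:flat}. Let $\sigma$ be an equation of the support of the
positive part of $f^\sharp\Delta$. After multiplication by $\sigma$, the vector fields of
$\pp^n$ become sections of the pull-back by $f$ of the logarithmic tangent sheaf of
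$(\pp^n,\Delta)$. The main point is that this also holds at every log canonical place
(Lemma~\ref{lem:fields}). Taking norms, we see that on a general surface this sheaf is nef
up to an error of size $\epsilon$ (Lemma~\ref{lem:nef}). Standard pairs form a bounded
family and ampleness is an open condition, so the error can be removed. The toric cover
then comes from theorems of Lu and Taji~\cite{LT18} and of Druel and Lo Bianco~\cite{DLB22}.
Pushing forward along an endomorphism to make the tangent sheaf positive is an idea that
also appears in the work of Matsumura and Zhong~\cite{MZ26}.

For Theorem~\ref{thm:main}, we compare the Riemann--Hurwitz formulas for $f$, $h$, and
$f\circ g$, as in the classical proofs. The averaged branch divisor of $h$ is always log
canonical. If $b/a$ is large, then it almost dominates $\Delta_f$, and the ACC for log
canonical thresholds gives (1). If $b/a$ is bounded, then $f$ and $h$ have nearly the same
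ramification, and this common ramification defines $\Delta$.
Theorem~\ref{thm:flat} then gives (2).

The hardest case of (3) is the one in which $b/a$ is bounded. Here, the excess ramification
of $f$ and $h$ is measured by a sum of greatest common divisors of ramification indices over
$\lfloor\Delta\rfloor$. By restricting the logarithmic forms of the toric cover to lines,
we show that $\lfloor\Delta\rfloor$ is a union of hyperplanes and we get a sharp bound for
the degree of its preimage (Proposition~\ref{prop:lines}). An inequality for partitions of
coprime integers then leaves no room for excess ramification of $f$.

\section{Preliminaries}

In this section, we fix notation and prove some lemmas on pairs, toric covers, and
ramification. We work over $\cc$ and follow~\cite{Kol13} for the singularities of pairs.
All constants, including those implicit in $O(\cdot)$, depend only on $n$.

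\subsection{Standard pairs}
A divisor $\Delta$ on $\pp^n$ has {\em standard coefficients} if
\[
\Delta=\sum_B\Big(1-\frac{1}{\ell_B}\Big)B
\qquad\text{with }\ell_B\in\zz_{>0}\cup\{\infty\}.
\]
Here, $B$ runs over all the prime divisors. We write $d_B:=\deg B$.
Thus, $(\pp^n,\Delta)$ is a standard pair if it is log canonical and $\deg\Delta=n+1$.
The set of standard coefficients satisfies the descending chain condition, so $n+1$ is a sum of
nonzero standard coefficients in only finitely many ways. Hence, standard pairs form a
bounded family.

If $f$ has ramification index $e$ along a prime divisor $E$ with $f(E)=B$, then the
coefficient of $E$ in $f^\sharp\Delta$ is $1-e/\ell_B$. So $f$ is a cover of the pair if and
only if $e$ divides $\ell_B$ whenever $\ell_B$ is finite. In this case,
$\Delta_f\leq\Delta$, and the support of $f^\sharp\Delta$ has degree at most $2(n+1)$.

\begin{lemma}\label{lem:gap}
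There is a rational number $0<\delta<1$, depending only on $n$, with the following property.
Let $(\pp^n,\Theta)$ be log canonical with $\deg\Theta\leq n+1$. If $\Delta$ has standard
coefficients and $(1-\delta)\Delta\leq\Theta$, then $(\pp^n,\Delta)$ is log canonical and
$\deg\Delta\leq n+1$.
\end{lemma}

\begin{proof}
The log canonical thresholds of divisors with standard coefficients on $\pp^n$ satisfy the
ascending chain condition~\cite[Theorem 1.1]{HMX14}. Their degrees satisfy the descending
chain condition. So, for $\delta$ small, no threshold lies in $[1-\delta,1)$ and no degree
lies in $(n+1,(n+1)/(1-\delta)]$.
\end{proof}

We keep this $\delta$ for the rest of the article.

\subsection{Toric covers}
Let $\GG\to A$ be a torus bundle with structure group $\TT$. We allow $\TT$ or $A$ to be
trivial. If $F$ is a smooth projective toric variety with torus $\TT$, then we call the pair
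\[
(V,D):=(\GG\times^{\TT}F,\ \GG\times^{\TT}(F\setminus\TT))
\]
a {\em toric log Calabi--Yau fibration} over $A$. The bundle $\Omega^1_V(\log D)$ is the
pull-back of an extension of $\OO_A^{\oplus\dim\TT}$ by the trivial bundle $\Omega^1_A$.

\begin{definition}\label{def:toric-cover}
A {\em reduced model} of a standard pair $(\pp^n,\Delta)$ is a generically finite surjective
morphism $\rho\colon V\to\pp^n$ from a normal projective variety, together with a reduced
divisor $D$, such that $K_V+D=\rho^*(K_{\pp^n}+\Delta)$ and $D$ contains every divisor
contracted by $\rho$. It is a {\em toric cover} if $(V,D)$ is a toric log Calabi--Yau
fibration over an abelian variety. It is {\em Galois} if the extension of function fields is.
\end{definition}

In a reduced model, a prime divisor that is not in $D$ maps onto a divisor $B$ with
$\ell_B<\infty$. Every ramification index of $\rho$ over such a divisor $B$ equals $\ell_B$.

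\begin{definition}\label{def:isogeny}
An endomorphism $f$ of $\pp^n$ is a {\em quotient of an isogeny} if there is a commutative
diagram
\[
\xymatrix{
\GG'\ar[r]^-{\iota}\ar[d]_-{\rho'} & \GG\ar[d]^-{\rho}\\
\pp^n\ar[r]_-{f} & \pp^n
}
\]
in which $\iota$ is a finite \'etale morphism of torus bundles, $\rho$ is dominant and
generically finite and Galois, and $\GG'$ maps birationally onto a component of the fiber
product.
\end{definition}

\begin{lemma}\label{lem:etale}
If a standard pair has a toric cover, then it has a Galois toric cover, and every cover of
the pair is a quotient of an isogeny.
\end{lemma}

\begin{proof}
Let $(V,D)$ be a toric cover and set $\GG:=V\setminus D$. Let $L$ be a finite extension of
$\cc(\pp^n)$ whose ramification indices over $B$ divide $\ell_B$ whenever $\ell_B<\infty$.
Let $\GG'$ be the normalization of $\GG$ in a compositum of $L$ and $\cc(V)$.
By Abhyankar's lemma and purity, $\GG'\to\GG$ is \'etale. The image of $\pi_1(\TT)$ is central
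in $\pi_1(\GG)$. So the action of $\TT$ lifts to a free action on $\GG'$ of an isogenous torus
$\TT'$, and $\GG'/\TT'$ is \'etale over $A$. Thus, $\GG'$ is a torus bundle.
The normalization of $V$ in $\cc(\GG')$ is the toric bundle given by the same fan in a
sublattice. Subdividing this fan, we obtain a toric cover.

For the first claim, take $L$ to be the Galois closure of $\cc(V)$. For the second claim,
start from a Galois toric cover and take $L$ to be the extension defined by $f$.
\end{proof}

\subsection{Ramification indices}
Let $f$ be an endomorphism of degree $a$, let $B$ be a prime divisor, and write
$f^*B=\sum e_iE_i$. The local monodromy at a general point of $B$ permutes the $a^n$ sheets
of $f$. Let $e=e_B$ be the length of the cycle through a sheet chosen uniformly at random.
By the projection formula, the sheet belongs to $E_i$, where $e=e_i$, with probability
\begin{equation}\label{eq:prob}
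\frac{e_i\deg E_i}{a\,d_B}.
\end{equation}
We write $\Prob_B$ and $\Ex_B$ for probability and expectation.
Let $R$ be the ramification divisor of $f$. The {\em averaged branch divisor} of $f$ is
\[
\Theta_f:=a^{-n}f_*R=\sum_B\Ex_B\Big(1-\frac1e\Big)B.
\]
We have $\Theta_f\leq\Delta_f$ and $\deg\Theta_f=(n+1)(1-1/a)$.
The next lemma is a form of~\cite[Lemma 1.1]{FG12}.

\begin{lemma}\label{lem:average}
The pair $(\pp^n,\Theta_f)$ is log canonical.
\end{lemma}

\begin{proof}
Let $v$ be a divisorial valuation over the target. Let $w_j$ be its extensions, with
ramification indices $e_j$ and residue degrees $n_j$. The log discrepancies satisfy
$e_jA(v)=A(w_j)+w_j(R)$. Therefore,
$v(f_*R)=\sum n_jw_j(R)\leq\sum n_je_jA(v)=a^nA(v)$.
\end{proof}

Now, consider a Ritt square of type $(a,b)$. We write $e$ for the random variable of $f$ and
$m$ for that of $h$. The map $(g,k)$ identifies a general fiber of $f\circ g$ with the product
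of the fibers of $f$ and $h$. So the random variable of $f\circ g$ is $[e,m]:=\lcm(e,m)$,
where $e$ and $m$ are independent. Taking the degrees of the three averaged branch divisors,
we get
\begin{equation}\label{eq:RH}
\sum_Bd_B\,\Ex_B\Big(1-\frac1x\Big)=(n+1)\Big(1-\frac1c\Big)
\quad\text{for }(x,c)=(e,a),\ (m,b),\ ([e,m],ab).
\end{equation}

\section{Almost crepant endomorphisms}

In this section, we prove Theorem~\ref{thm:flat}. The first lemma produces logarithmic
vector fields, and the second one turns them into a positivity statement.

\begin{lemma}\label{lem:fields}
Let $\rho\colon(V,D)\to(\pp^n,\Delta)$ be a reduced model, and let $V^\circ$ be its simple
normal crossing locus. Let $f$ be an endomorphism of $\pp^n$, let $\Sigma$ be the support of
the positive part of $f^\sharp\Delta$, and let $\sigma$ be an equation of $\Sigma$.
Let $X$ be the normalization of a component of the fiber product of $f$ and $\rho$, with
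projections $p\colon X\to\pp^n$ and $q\colon X\to V$. Then, for every
$\theta\in H^0(\pp^n,T_{\pp^n})$, the rational section $\sigma\theta$ of
\[
q^*T_V(-\log D)\otimes p^*\OO(\Sigma)
\]
is regular on $q^{-1}(V^\circ)$.
\end{lemma}

\begin{proof}
It is enough to check this at the valuation $v$ of a prime divisor of $X$.
As $q$ is finite, the image $Q\subset V$ of this divisor is a prime divisor.

Assume that $Q\subset D$. Let $\omega_1,\dots,\omega_n$ be a basis of $\Omega^1_V(\log D)$ at
the generic point of $Q$. These forms are also a basis of the logarithmic $1$-forms at $v$.
Let $x_1,\dots,x_n$ be coordinates on an affine chart of the source of $f$ that meets the
center of $v$, and write
\[
\omega:=\omega_1\wedge\dots\wedge\omega_n=J\,dx_1\wedge\dots\wedge dx_n.
\]
Since $q^*(K_V+D)=p^*(K_{\pp^n}+f^\sharp\Delta)$ and $f^\sharp\Delta\leq\Sigma$, we have
$v(J)=-v(f^\sharp\Delta)\geq-v(\Sigma)$. Furthermore,
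\[
\omega_j\Big(\frac{\partial}{\partial x_1}\Big)
=J\cdot\frac{\omega_j\wedge dx_2\wedge\dots\wedge dx_n}{\omega}.
\]
The fraction is regular at $v$, because its numerator is a logarithmic form and $\omega$
generates the logarithmic $n$-forms. The same holds for the other coordinates.
So $\omega_j(\sigma\theta)$ is regular at $v$.

Assume that $Q\not\subset D$. Then $Q$ maps onto a divisor $B$ with ramification index
$\ell_B$, and the center of $v$ on the source of $f$ is a divisor $E$ over $B$, say of
ramification index $e$. Let $y_1,\dots,y_n$ be local coordinates at a general point of $B$,
with $B=\{y_1=0\}$, and let $z$ be a local equation of $Q$. The forms
$z\,dy_1/y_1,dy_2,\dots,dy_n$ are a basis of $\Omega^1_V$ at the generic point of $Q$.
The functions $\theta(y_j)$ are regular along $E$. If $v$ is normalized by $v(E)=1$, then
$v(z\,\theta(y_1)/y_1)\geq e/\ell_B-1>-1$. This bound is negative only if $E\subset\Sigma$.
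\end{proof}

\begin{lemma}\label{lem:nef}
Let $S$ be a smooth projective surface with a nef divisor $H$ and a very ample divisor $A_S$.
Let $\mathcal{E}$ be a vector bundle of rank $n$ on $S$ with $\det\mathcal{E}\equiv0$.
Let $\pi\colon P\to S$ be the bundle of its one-dimensional quotients, with tautological
class $\xi$. Let $A_P$ be an ample divisor on $P$ such that $T_P(A_P)$ is globally generated.

Let $\varphi\colon S'\to S$ be a finite surjective morphism from a normal surface, and let
$L\equiv\epsilon\varphi^*H$ be a line bundle. If $\varphi^*\mathcal{E}\otimes L$ has $n$
generically independent sections, then
\[
\xi+\epsilon\pi^*H+n\epsilon(H\cdot A_S)A_P
\]
is nef.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_n$ be the sections, and let $Z\equiv nL$ be the zero divisor of their
determinant. Set $N:=\deg\varphi$, and let $\psi\colon P'\to P$ be the base change of
$\varphi$. We regard the $s_i$ as sections of a line bundle on $P'$. By Cramer's rule,
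their base ideal contains the ideal of the pull-back of $Z$.

Let $\Gamma\subset P$ be a curve and let $x\in\Gamma$. The valuation $\mult_x$ has finitely
many extensions $w$ to $\cc(P')$. A general linear combination $s$ of the $s_i$ satisfies
$w(s)=\min_iw(s_i)\leq w(Z)$ for all of them. So the effective $\qq$-divisor
$G:=\frac1N\psi_*\operatorname{div}(s)\equiv\xi+\epsilon\pi^*H$ satisfies
\[
\mult_xG\leq\frac1N\mult_{\pi(x)}\varphi_*Z\leq\frac1N\,\varphi_*Z\cdot A_S
=n\epsilon(H\cdot A_S).
\]
Now, we differentiate, as in~\cite{EKL95}. Let $\mu\leq N\mult_xG$ be the multiplicity of $NG$
at a general point of $\Gamma$. The $\mu$-jet of an equation of $NG$ is a nonzero section of
$\operatorname{Sym}^\mu\Omega^1_P(NG)|_\Gamma$. As $\Omega^1_P$ is a subbundle of a sum of
copies of $\OO(A_P)$, we get $(NG+\mu A_P)\cdot\Gamma\geq0$.
\end{proof}

We will use two known results. The first one is~\cite[Theorem 1.4]{LT18}, which extends a
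theorem of Greb, Kebekus, and Peternell~\cite{GKP16}. The second one is a case of the main
theorem of~\cite{DLB22}.

\begin{theorem}[Lu--Taji]\label{thm:LT}
Let $V$ be a projective klt variety of dimension $n$ with an ample divisor $A_V$.
Let $\mathcal{T}$ be an $A_V$-semistable reflexive sheaf whose orbifold Chern characters
satisfy $\widehat{\rm ch}_1(\mathcal{T})\cdot A_V^{n-1}=
\widehat{\rm ch}_2(\mathcal{T})\cdot A_V^{n-2}=0$. Then the reflexive pull-back of
$\mathcal{T}$ to some finite quasi-\'etale cover of $V$ is locally free and flat.
\end{theorem}

\begin{theorem}[Druel--Lo Bianco]\label{thm:DLB}
Let $V$ be a projective manifold and let $D$ be a reduced simple normal crossing divisor with
$-(K_V+D)$ nef. Assume that $T_V(-\log D)$ is trivial on the normalization of every rational
curve. Then $(V,D)$ is a locally trivial fibration over a projective manifold, whose fiber is
a toric variety with its toric boundary.
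\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
If $n=1$, then the index one cover is a Galois toric cover of degree at most $6$.
So let $n\geq2$, and assume that the statement fails. Then there are standard pairs
$(\pp^n,\Delta_i)$ and endomorphisms $f_i$ of degree $a_i$ with the following properties.
The support $\Sigma_i$ of the positive part of $f_i^\sharp\Delta_i$ satisfies
$\epsilon_i:=\deg\Sigma_i/a_i\to0$, and $(\pp^n,\Delta_i)$ has no Galois toric cover of
degree at most $i$.

By boundedness and Noetherian induction, we may pass to a subsequence and assume that the
$\Delta_i$ are the fibers at points $w_i$ of a family over an irreducible variety $W$, and
that every dense open subset of $W$ contains almost all the $w_i$. This persists if we replace
$W$ with a variety that is \'etale over it. So we may spread out over $W$ any construction made on
the geometric generic fiber. This fiber is a standard pair over a field that is abstractly
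isomorphic to $\cc$. It suffices to show that it has a toric cover, possibly after a field
extension. Indeed, it then has a Galois toric cover by Lemma~\ref{lem:etale}. Spreading this out gives
Galois toric covers of a fixed degree for almost all $i$, which is a contradiction.

\medskip
\emph{Step 1. We construct a family of vector bundles on surfaces.}

Let $(V,D)$ be a $\qq$-factorial dlt modification of the index one cover of the geometric
generic pair. It is a reduced model, $V$ is klt, and $K_V+D\sim0$.
Set $\mathcal{T}:=T_V(-\log D)$. Fix a very ample divisor $A_V$, and spread out these data
over $W$.

Let $W_1\to W$ be the Grassmann bundle that parametrizes intersections of $n-2$ members
of $|A_V|$. Over the geometric generic point of $W_1$, we get a surface $S_0\subset V$ with
quotient singularities. By Mumford's construction~\cite{Mum83}, there is a finite surjective
morphism $S_1\to S_0$ from a normal surface such that the reflexive pull-back
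$\mathcal{E}_1$ of $\mathcal{T}$ is locally free. The orbifold Chern numbers of
$\mathcal{T}$ against $A_V^{n-2}$ are those of $\mathcal{E}_1$, divided by the degree of this
morphism. Let $S\to S_1$ be a resolution. Let $\mathcal{E}$ and $H$ be the pull-backs to $S$
of $\mathcal{E}_1$ and $\OO_{\pp^n}(1)$. The determinant of $\mathcal{E}$ is trivial.
Choose $A_S$ and $A_P$ as in Lemma~\ref{lem:nef}. We spread out all these data over an
irreducible variety $W_2$ that is \'etale over $W_1$.

\medskip
\emph{Step 2. The bundle $\mathcal{E}$ is nef.}

Fix a large $i$, and consider the fibers of our data at a general point of $W_2$ over $w_i$.
In this step, we denote them by the same letters until we return to the generic point.
Apply Lemma~\ref{lem:fields} to $f_i$ and to $n$ generically independent vector fields on
$\pp^n$. As $S_0$ is general, the resulting sections are independent at every point of $X$
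over the generic point of $S_0$.

Let $S_1'$ be the normalization of a component of $S_1\times_VX$ that dominates $S_1$.
Let $L$ be the pull-back of $\OO(\Sigma_i)$. Outside the finitely many points over
$V\setminus V^\circ$, our sections give sections of the pull-back of $\mathcal{E}_1$ to
$S_1'$, twisted by $L$. They extend over these points, as $S_1'$ is normal.
Pull them back to the normalization $\varphi\colon S'\to S$ of $S$ in $\cc(S_1')$.
Since $f_i^*\OO(1)\simeq\OO(a_i)$, we have $L\equiv\epsilon_i\varphi^*H$ on $S'$.
By Lemma~\ref{lem:nef}, the class
\[
\xi+\epsilon_i\big(\pi^*H+n(H\cdot A_S)A_P\big)
\]
is nef on this fiber.

Let $\tau>0$ be rational. As $\epsilon_i\to0$, the class $\xi+\tau A_P$ is ample on some
closed fiber over $W_2$. By openness of ampleness, it is ample on the geometric generic fiber.
Since $\tau$ is arbitrary, $\mathcal{E}$ is nef on the geometric generic fiber.
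We work on this fiber for the rest of the proof.

\medskip
\emph{Step 3. We construct the toric cover.}

A nef bundle with trivial determinant is numerically flat. So $c_2(\mathcal{E})=0$, and
$\mathcal{E}$ is semistable on every curve~\cite{DPS94}. In particular, $\mathcal{T}$ is
semistable on a general complete intersection curve, and so it is $A_V$-semistable.
By Theorem~\ref{thm:LT}, there is a finite quasi-\'etale cover $(V',D')\to(V,D)$ such that
$T_{V'}(-\log D')$ is locally free and flat. The pair $(V',D')$ is again a reduced model,
and it is log canonical.

Let $\mu\colon V''\to V'$ be a functorial log resolution, and let $D''$ be the sum of the
strict transform of $D'$ and the reduced exceptional divisor. Logarithmic vector fields lift
to $V''$ by~\cite[\S4]{GKK10}. So there is an injection
\[
\mu^*T_{V'}(-\log D')\longrightarrow T_{V''}(-\log D'').
\]
Taking determinants, we get $K_{V''}+D''\leq\mu^*(K_{V'}+D')$. The opposite inequality holds
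because $(V',D')$ is log canonical. Hence, the injection is an isomorphism, and $(V'',D'')$ is
a log smooth reduced model with flat logarithmic tangent bundle.

A flat bundle on $\pp^1$ is trivial. By Theorem~\ref{thm:DLB}, the pair $(V'',D'')$ is a
locally trivial fibration in toric pairs over a projective manifold $A$. The automorphism
group of a projective toric pair is a finite extension of the torus. So, after a finite
\'etale cover of $A$, the fibration is associated with a principal torus bundle, and its
relative logarithmic tangent bundle is trivial. The rational Chern classes of the flat bundle
$T_{V''}(-\log D'')$ vanish, hence so do those of $A$. By Yau's theorem~\cite{Yau78}, a finite
\'etale cover of $A$ is an abelian variety. The corresponding base change of $(V'',D'')$ is a
toric cover.
\end{proof}

\section{Restricting toric covers to lines}

In this section, we show that an endomorphism of degree prime to that of the toric cover
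cannot absorb too much of the fractional part of $\Delta$.
Given a standard pair $(\pp^n,\Delta)$ and an endomorphism $f$, set
\begin{equation}\label{eq:gamma}
\gamma_f:=\sum_E\Big(1-\frac{\gcd(e_E,\ell_{f(E)})}{\ell_{f(E)}}\Big)\deg E.
\end{equation}
The sum runs over the prime divisors $E$ with $\ell_{f(E)}<\infty$, and $e_E$ is the
ramification index of $f$ along $E$.

\begin{proposition}\label{prop:lines}
Let $(\pp^n,\Delta)$ be a standard pair that has a Galois toric cover with group $G$.
Assume that $\lfloor\Delta\rfloor$ has $t\geq1$ components. Then these components are
hyperplanes. Moreover, $\gamma_f\geq n+1-t$ for every endomorphism $f$ whose degree is prime
to $|G|$.
\end{proposition}

The proof is a coherent version of Scott's inequality~\cite{Sco77}. For totally invariant
divisors, the linearity statement is proved in~\cite{LM26,MY26} by other methods.

\begin{proof}
If $f$ is the identity, then $\gamma_f=n+1-\deg\lfloor\Delta\rfloor$. So the second claim
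implies the first one.

Let $\rho\colon(V,D)\to(\pp^n,\Delta)$ be the toric cover, with base $A$, and set
$\Omega:=\Omega^1_V(\log D)$. Let $U\subset\pp^n$ be an open set, with complement of codimension
at least two, over which $\rho$ is finite. Then $G$ acts on $V_U:=\rho^{-1}(U)$.
Let $\Lambda$ be a general line in the source of $f$, so that $f(\Lambda)\subset U$.
Let $\Gamma$ be the normalization of $\Lambda\times_UV_U$. The topological degrees of $f$
and $\rho$ are coprime, so their fiber product is irreducible. By Bertini's theorem, $\Gamma$ is a
connected $G$-cover of $\Lambda$. We write $\Omega_\Gamma$ for the pull-back of the vector
bundle $\Omega$ to $\Gamma$. It has degree zero. We estimate the dimension of
$H^0(\Gamma,\Omega_\Gamma)^G$ in two ways.

First, we bound it from above. Let $X$ be a resolution of the fiber product of $f$ and
$\rho$. The curve $\Gamma$ is a general complete intersection in a free and big linear system
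on $X$. By Kawamata--Viehweg vanishing, applied to the successive members, $H^1(X,\OO_X)$
injects into $H^1(\Gamma,\OO_\Gamma)$. As $X$ dominates $A$, the map
$H^1(A,\OO_A)\to H^1(\Gamma,\OO_\Gamma)$ is injective. Recall that $\Omega$ is the pull-back of
an extension of two trivial bundles on $A$. Comparing the long exact sequences on $A$ and
$\Gamma$, we see that every section of $\Omega_\Gamma$ comes from a form
$\eta\in H^0(V,\Omega)$. Such a form is closed. If the section is $G$-invariant, then it also
comes from the average of $\eta|_{V_U}$ over $G$. This average descends to a closed rational
form on $\pp^n$ whose only poles are logarithmic poles along $\lfloor\Delta\rfloor$.
A form of this kind is determined by its $t$ constant residues $c_B$, and these satisfy
$\sum c_Bd_B=0$. Thus,
\[
\dim H^0(\Gamma,\Omega_\Gamma)^G\leq t-1.
\]

Now, we bound it from below. Let $\mathcal{V}$ be the invariant part of the push-forward of
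$\Omega_\Gamma$ to $\Lambda$. It is a bundle of rank $n$. Its pull-back is a subsheaf of
$\Omega_\Gamma$, with equality away from the preimage of $\Delta$. Consider a point of
$\Lambda\cap E$, with local coordinate $x$, where $f(E)=B$ is a component of $\Delta$.
Choose local coordinates $y_1,\dots,y_n$ on the target with $B=\{y_1=0\}$.
If $\ell_B=\infty$, then $dy_1/y_1,dy_2,\dots,dy_n$ is an invariant frame of $\Omega$, so
equality holds here too. If $\ell=\ell_B$ is finite, then a frame of $\Omega$ is
$y_1^{1/\ell}dy_1/y_1,dy_2,\dots,dy_n$. So a frame of $\mathcal{V}$ is
\[
x^{\lceil e_E/\ell\rceil}\,\frac{dy_1}{y_1},\ dy_2,\ \dots,\ dy_n.
\]
Comparing determinants, we obtain
\[
\deg\mathcal{V}=-\sum_E\Big(\Big\lceil\frac{e_E}{\ell_{f(E)}}\Big\rceil
-\frac{e_E}{\ell_{f(E)}}\Big)\deg E\geq-\gamma_f.
\]
By Riemann--Roch, $n-\gamma_f\leq h^0(\Lambda,\mathcal{V})\leq t-1$.
\end{proof}

\section{Unbalanced Ritt squares}

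In this section, we treat the squares with $b\geq C_1a$, where $C_1:=2(n+1)/\delta$.

\begin{proposition}\label{prop:unbalanced}
Consider a Ritt square of type $(a,b)$ with $b\geq C_1a$. Then $f$ is of Calabi--Yau type.
If $a$ is large enough, then $f$ is a cover of a standard pair.
\end{proposition}

\begin{proof}
Subtracting two of the equalities~\eqref{eq:RH}, we get
\begin{equation}\label{eq:diff}
\sum_Bd_B\,\Ex_B\Big(\frac1m-\frac1{[e,m]}\Big)\leq\frac{n+1}{b}.
\end{equation}
All the terms are nonnegative. Fix $B$, and fix a value of $m$ that is not divisible by
$\nu_B$. Then some ramification index $e_i$ of $f$ over $B$ does not divide $m$.
By~\eqref{eq:prob}, the expectation over $e$ of $1/m-1/[e,m]$ is at least
\[
\frac{e_i}{a\,d_B}\cdot\frac1m\Big(1-\frac{\gcd(e_i,m)}{e_i}\Big)\geq\frac{1}{a\,d_B\,m}.
\]
By~\eqref{eq:diff}, the values of $m$ that are not divisible by $\nu_B$ contribute at most
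$(n+1)a/b\leq\delta/2$ to $\Ex_B(1/m)$. The remaining values contribute at most $1/\nu_B$.
Hence, if $\nu_B\geq2$, then
\[
\Ex_B\Big(1-\frac1m\Big)\geq1-\frac1{\nu_B}-\frac\delta2\geq(1-\delta)\Big(1-\frac1{\nu_B}\Big).
\]
This means that $(1-\delta)\Delta_f\leq\Theta_h$. By Lemmas~\ref{lem:average}
and~\ref{lem:gap}, the endomorphism $f$ is of Calabi--Yau type.

Let $\Delta$ be obtained from $\Delta_f$ by raising to $1$ the coefficient of every $B$ with
$\nu_B>1/\delta$. Then $(1-\delta)\Delta\leq\Delta_f$. By Lemma~\ref{lem:gap}, the pair
$(\pp^n,\Delta)$ is log canonical and
\[
(n+1)(1-1/a)=\deg\Theta_f\leq\deg\Delta\leq n+1.
\]
The denominator of $\deg\Delta$ is bounded. So $\deg\Delta=n+1$ for large $a$.
By construction, $f$ is a cover of $(\pp^n,\Delta)$.
\end{proof}

\section{Balanced Ritt squares}

In this section, we treat the squares with $b<C_1a$ and we prove the main theorems.
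Given $\Delta$, we write $\sum_{\rm fin}$ and $\sum_\infty$ for sums over the prime divisors
$B$ with $\ell_B<\infty$ and $\ell_B=\infty$, respectively.

\begin{proposition}\label{prop:balanced}
Consider a Ritt square of type $(a,b)$ with $b<C_1a$ and $a$ large enough.
Then there is a standard pair $(\pp^n,\Delta)$, whose finite $\ell_B$ are at most
$2/\delta$, such that
\begin{equation}\label{eq:close}
\sum\nolimits_{\rm fin}d_B\big(\Prob_B(e\neq\ell_B)+\Prob_B(m\neq\ell_B)\big)=O(1/a).
\end{equation}
The supports of $f^\sharp\Delta$ and $h^\sharp\Delta$ have degree $O(1)$.
\end{proposition}

\begin{proof}
Set
\[
\eta_B:=\Ex_B\Big(\frac1e+\frac1m-\frac2{[e,m]}\Big).
\]
By~\eqref{eq:RH}, we have $\sum d_B\eta_B\leq2(n+1)/a$. The expression in parentheses is
nonnegative, and it is at least $1/(2\min(e,m))$ if $e\neq m$. So, for every positive integer
$\ell$,
\begin{equation}\label{eq:eta}
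\Prob_B(e\neq\ell)\,\Prob_B(m=\ell)+\Prob_B(e=\ell)\,\Prob_B(m\neq\ell)\leq2\ell\eta_B.
\end{equation}

If $\Ex_B(1/m)\leq\delta$, then we set $\ell_B:=\infty$. Otherwise,
$\Prob_B(m\leq2/\delta)\geq\delta/2$, and we choose $\ell_B\leq2/\delta$ with
$\Prob_B(m=\ell_B)\geq\delta^2/4$. In the latter case,~\eqref{eq:eta} gives
$\Prob_B(e\neq\ell_B)=O(\eta_B)$. For large $a$, this is at most $1/2$, and
then~\eqref{eq:eta} gives $\Prob_B(m\neq\ell_B)=O(\eta_B)$. This proves~\eqref{eq:close}.

Set $\Delta:=\sum(1-1/\ell_B)B$. For large $a$, we have $(1-\delta)\Delta\leq\Theta_h$.
Indeed, this holds by definition along $\lfloor\Delta\rfloor$, and by~\eqref{eq:close} along the
other components. By Lemmas~\ref{lem:average} and~\ref{lem:gap}, the pair $(\pp^n,\Delta)$ is
log canonical and $\deg\Delta\leq n+1$. By~\eqref{eq:close}, we also have
$\deg\Delta\geq\deg\Theta_h-O(1/a)=n+1-O(1/a)$. The denominator of $\deg\Delta$ is bounded, so
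$\deg\Delta=n+1$ for large $a$.

We may now rewrite~\eqref{eq:RH} as
\begin{equation}\label{eq:RH2}
\sum\nolimits_\infty d_B\,\Ex_B\Big(\frac1x\Big)
=\frac{n+1}{c}+\sum\nolimits_{\rm fin}d_B\,\Ex_B\Big(\frac1{\ell_B}-\frac1x\Big),
\end{equation}
for the same three pairs $(x,c)$. Take $(x,c)=(e,a)$. By~\eqref{eq:prob}, the left side is
$1/a$ times the degree of the reduced preimage of $\lfloor\Delta\rfloor$ under $f$.
By~\eqref{eq:close}, the right side is $O(1/a)$. The other components of $f^\sharp\Delta$ are
those with $e\neq\ell_B<\infty$. Their total degree is $O(1)$ by~\eqref{eq:prob}
and~\eqref{eq:close}. The same argument applies to $h$.
\end{proof}

Coprimality enters through the following lemma.

\begin{lemma}\label{lem:partitions}
Let $6\leq a<b$ be coprime integers. Let $a=e_1+\dots+e_r$ and $b=m_1+\dots+m_s$ be
partitions, and set $S:=\sum_{i,j}\gcd(e_i,m_j)$.
\begin{enumerate}
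\item If $r=1$, then $S\leq1+a(s-1)$.
\item If $r\geq2$, then $S\leq b(r-1)+a(s-1)-a/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $r=1$. Some $m_j$ is not divisible by $a$. If there is only one such part, then it
is prime to $a$. If there are at least two, then each contributes at most $a/2$.
This proves (1).

Assume that $r\geq2$. We have
\[
b(r-1)+a(s-1)-S=\big(b(r-1)-a\big)+\sum_{i,j}\big(e_i-\gcd(e_i,m_j)\big),
\]
and all the terms on the right are nonnegative. Suppose that their sum is less than $a/8$.
Then $r=2$ and $b<9a/8$. Moreover, every part $e_i\geq a/4$ divides all the $m_j$, so it
divides $b$. Say $e_1\geq a/2$. As $e_1$ is a proper divisor of $b$, we get $e_1<9a/16$.
Hence, $e_2>7a/16$ divides $b$ as well. A common divisor of $e_1$ and $e_2$ divides $a$ and
$b$, so $e_1$ and $e_2$ are coprime. Therefore, $7a^2/32<e_1e_2\leq b<9a/8$. This contradicts
$a\geq6$.
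\end{proof}

\begin{proposition}\label{prop:exact}
In the setting of Proposition~\ref{prop:balanced}, assume that $(\pp^n,\Delta)$ has a Galois
toric cover with group $G$, and that $a$, $b$, and $|G|$ are pairwise coprime.
If $a$ is large enough, then $f$ is a cover of $(\pp^n,\Delta)$.
\end{proposition}

\begin{proof}
We measure the excess ramification of $f$ and $h$ by the nonnegative numbers
\[
\alpha:=\sum\nolimits_{\rm fin}d_B\,\Ex_B\Big(\frac1{\ell_B}-\frac1{[e,\ell_B]}\Big),
\qquad
\beta:=\sum\nolimits_{\rm fin}d_B\,\Ex_B\Big(\frac1{\ell_B}-\frac1{[m,\ell_B]}\Big).
\]
If $f$ is not a cover of the pair, then some ramification index $e_i\geq2$ does not divide the
corresponding finite $\ell_B$. By~\eqref{eq:prob}, this gives
$\alpha\geq1/(a\ell_B)\geq\delta/(2a)$. So it suffices to prove that $\alpha=O(1/a^2)$.

\medskip
\emph{Step 1. We compute $\alpha+\beta$ from the ramification over $\lfloor\Delta\rfloor$.}

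The function
\[
\frac1{[e,m]}-\frac1{[e,\ell]}-\frac1{[m,\ell]}+\frac1\ell
\]
has absolute value at most $2$, and it vanishes if $e=\ell$ or $m=\ell$. As $e$ and $m$ are
independent,~\eqref{eq:close} gives
\[
\sum\nolimits_{\rm fin}d_B\,\Ex_B\Big(\frac1{\ell_B}-\frac1{[e,m]}\Big)=\alpha+\beta+O(1/a^2).
\]
By~\eqref{eq:RH2} with $(x,c)=([e,m],ab)$, we obtain
\begin{equation}\label{eq:excess}
\sum\nolimits_\infty d_B\,\Ex_B\Big(\frac1{[e,m]}\Big)=\alpha+\beta+O(1/a^2).
\end{equation}
If $\lfloor\Delta\rfloor=0$, then we are done. So assume that $\lfloor\Delta\rfloor$ has
$t\geq1$ components. We have $t\leq n+1$, and the components are hyperplanes by
Proposition~\ref{prop:lines}.

Let $B$ be one of them. Listing the ramification index of each component $E$ of $f^*B$ exactly
$\deg E$ times, we get a partition $a=e_1+\dots+e_{r_B}$. In the same way, $h^*B$ gives a
partition $b=m_1+\dots+m_{s_B}$. Set $S_B:=\sum_{i,j}\gcd(e_i,m_j)$.
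By~\eqref{eq:prob}, we have $\Ex_B(1/[e,m])=S_B/(ab)$. Since $b<C_1a$,
equality~\eqref{eq:excess} becomes
\begin{equation}\label{eq:gcd}
\sum\nolimits_\infty S_B=ab(\alpha+\beta)+O(1).
\end{equation}

\medskip
\emph{Step 2. We bound the lengths of the partitions.}

By~\eqref{eq:prob} and~\eqref{eq:gamma}, we have
\[
\gamma_f=a\sum\nolimits_{\rm fin}d_B\,\Ex_B\Big(\frac1e-\frac1{[e,\ell_B]}\Big).
\]
So~\eqref{eq:RH2} with $(x,c)=(e,a)$ reads $\sum_\infty r_B=n+1+a\alpha-\gamma_f$.
Proposition~\ref{prop:lines} gives $\gamma_f\geq n+1-t$. The same argument applies to $h$.
Therefore,
\begin{equation}\label{eq:lengths}
\sum\nolimits_\infty(r_B-1)\leq a\alpha
\qquad\text{and}\qquad
\sum\nolimits_\infty(s_B-1)\leq b\beta.
\end{equation}

\medskip
\emph{Step 3. We conclude.}

Suppose that $r_B\geq2$ for some $B$. By Lemma~\ref{lem:partitions} and~\eqref{eq:lengths},
\[
\sum\nolimits_\infty S_B\leq t+ab\alpha+ab\beta-a/8.
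\]
This contradicts~\eqref{eq:gcd} for large $a$. Hence, $r_B=1$ for every component $B$ of
$\lfloor\Delta\rfloor$. Now, Lemma~\ref{lem:partitions}(1) and~\eqref{eq:lengths} give
$\sum_\infty S_B\leq t+ab\beta$. By~\eqref{eq:gcd}, we get $ab\alpha=O(1)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon$ and $M$ be as in Theorem~\ref{thm:flat}. We take $C>\max(C_1,M)$ large enough.
Statement (1) follows from Proposition~\ref{prop:unbalanced}.

Assume that $a\geq C$. Let $(\pp^n,\Delta)$ be the pair given by
Proposition~\ref{prop:unbalanced} if $b\geq C_1a$, and by Proposition~\ref{prop:balanced}
otherwise. In both cases, the support of $f^\sharp\Delta$ has degree $O(1)$. For $C$ large,
this degree is at most $\min(C,\epsilon a)$. By Theorem~\ref{thm:flat}, the pair has a Galois
toric cover of degree at most $M$. This proves (2).

If $b\geq C_1a$, then $f$ is a cover of the pair by construction. Otherwise, the hypothesis
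of (3) says that $a$ and $b$ are coprime and have no prime factor less than $C$.
Then they are prime to the degree of the toric cover, so $f$ is a cover of the pair by
Proposition~\ref{prop:exact}. In both cases, $\Delta_f\leq\Delta$, so $f$ is of Calabi--Yau
type. It is a quotient of an isogeny by Lemma~\ref{lem:etale}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
The degree of $(g,k)$ onto its image divides both $a^n$ and $b^n$, so the four maps form a
Ritt square. Take $C_0:=C^2$. If $a<C$, then $b\geq Ca$, and Theorem~\ref{thm:main}(1)
applies. If $a\geq C$, then Theorem~\ref{thm:main}(3) applies.
\end{proof}

\section{Examples and questions}

In this section, we test the hypotheses of Theorem~\ref{thm:main} and state two open
problems. As in Ritt's theorem, the map of larger degree need not be of Calabi--Yau type.

\begin{example}\label{ex:power}
Let $P_0,\dots,P_n$ be general forms of degree $d\geq1$, and let $r\geq1$ be prime to $a$.
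Then
\[
f=k=[x_i^a]_i,\qquad g=[x_i^rP_i(x_0^a,\dots,x_n^a)]_i,\qquad h=[x_i^rP_i^a]_i
\]
form a Ritt square of type $(a,r+ad)$. Here, $f$ is a cover of the toric boundary of $\pp^n$,
while $h$ has further branching that depends on the $P_i$.
\end{example}

The next example, from the family studied by Avanzi and Zannier~\cite{AZ03}, shows that
coprimality is needed in Theorem~\ref{thm:main}(3).

\begin{example}\label{ex:equal}
Let $a\geq5$ be a prime, and write $a=p+q$ with $p,q\geq1$. For general $\mu\in\cc$, set
\[
f=z^p(1-z)^q,\qquad h=\mu^pf,\qquad k=\frac{z^p-1}{\mu z^a-1},\qquad g=\mu z^qk.
\]
Then $1-g=z^{-p}(1-k)$, so $f\circ g=h\circ k$. As $p$ and $q$ are coprime, this is a Ritt square
of type $(a,a)$ on $\pp^1$. The map $f$ has three branch points, with $\nu=pq$, $a$, and $2$.
So $\deg\Delta_f>2$, and neither $f$ nor $h$ is of Calabi--Yau type.
\end{example}

The last example shows that coprimality alone is not enough, even if we allow the roles of
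$f$ and $h$ to be exchanged.

\begin{example}\label{ex:mixed}
Let $c\geq4$ be even. The integers $a:=c+1$ and $b:=2c$ are coprime. For small
$\lambda\neq0$, set
\[
h_0=(u^{2c}+v^{2c},\,u^cv^c),\qquad
k_0=(k_1,k_2)=\big(u(u^c+\lambda v^c),\,v(\lambda u^c+v^c)\big).
\]
The components of $h_0$ generate the invariants of the reflection group $G(2c,2,2)$, and
$h_0\circ k_0$ is invariant under this group. So $h_0\circ k_0=f_0\circ h_0$ for a pair $f_0$ of
binary forms of degree $a$ without common zeros. On $\pp^2$, with coordinates $[u:v:y]$,
the maps
\[
f=[f_0:y^a],\quad k=[k_0:y^a],\quad
g=[h_0:y^{b-a}(y^a+k_1)],\quad h=[h_0:y^{b-a}(y+u)^a]
\]
form a Ritt square of type $(a,b)$.

The endomorphism of $\pp^1$ defined by $f_0$ has a point of ramification index $c$ over
$\infty$. It also branches over $\pm2$ and over a fourth point, which comes from the critical
points of $k_0$. So $\Delta_f$ contains four concurrent lines whose coefficients add up to at
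least $5/2-1/c>2$, and $(\pp^2,\Delta_f)$ is not log canonical.
The map $h$ branches along the lines $u=\pm2v$, $v=0$, and $y=0$, and along the image of the
line $by+(b-a)u=0$. This gives $\deg\Delta_h\geq7/2-1/c-1/a>3$.
Thus, neither $f$ nor $h$ is of Calabi--Yau type.
\end{example}

In Example~\ref{ex:mixed}, all four maps preserve a pencil of lines. The map $h$ is Galois on
the base of the pencil, and $f$ is a power map on its members. This suggests the first
question.

\begin{question}
Consider a Ritt square of large coprime degrees in which neither $f$ nor $h$ is of
Calabi--Yau type. Is the square compatible with a nontrivial rational fibration, possibly
after a finite cover?
\end{question}

When $a$ is bounded, Theorem~\ref{thm:main} only says that $f$ is of Calabi--Yau type.
For $n=1$, every such $f$ occurs in Ritt squares with $b$ arbitrarily large~\cite{Pak18}.

\begin{question}
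For $n\geq2$, which endomorphisms of Calabi--Yau type occur in Ritt squares with $b$
arbitrarily large?
\end{question}

\end{document}
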